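\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}
\title[Localization of birational types]
{Localization of birational types and a residue formula for singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper proves a localization theorem for the birational type of a
singular complete variety with a group action. The theorem is a residue
formula with one local term. This term is an invariant of the singularities
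along a component of the fixed locus, and it can be computed without knowing
the action. We work over an algebraically closed field $k$ of characteristic
zero.

The simplest consequence is the following (Corollary \ref{oneorbit} and
Theorem \ref{explicit}). {\em Suppose that a connected linear algebraic group
acts on a normal complete variety $X$ with only one closed orbit, and let $p$
be a point of that orbit. Then the complete local ring $\hat\OO_{X,p}$
determines $X$ up to birational equivalence. If this ring is the completion
of an affine cone at its vertex, then $X$ is birational to that cone.}
For instance, $X$ is rational if its singularity at $p$ is one which occurs
on a toric variety or on a Schubert variety.

For a torus, Edidin and Graham \cite{EG} proved that equivariant Chow groups
localize to the fixed locus. They deduced Bott's residue formula, and raised
the problem of extending it to singular varieties. The local terms at
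isolated fixed points are Brion's equivariant multiplicities \cite{Brion};
their relation to the topology of the singularity is studied in \cite{GGL}.
All of this rests on inverting characters, so it gives no information about
unipotent groups. On the other hand, Bott's formula \cite{Bott} is a statement
about vector fields, and a vector field may generate the additive group
$\G_a$. On a nonsingular projective variety the zeros of such a field still
control the Hodge numbers, by the theorem of Carrell and Lieberman \cite{CL}.
Carrell conjectured that the variety is rational when the zero set is finite
and nonempty (see \cite{Carrell}); special cases are due to Konarski and to
Hwang.

On a singular variety these statements are false. In Section \ref{examples}
we will see that every ruled variety has a normal projective model on which
$\G_a$ acts with exactly one fixed point. One should therefore ask what the
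singularity at the fixed point remembers about the variety. For $\G_m$ the
birational type is remembered for an evident reason: an attractive fixed point
has an invariant affine neighborhood, which is a cone. An isolated fixed point
of $\G_a$ on a complete variety has no invariant affine neighborhood, and its
local ring comes with no grading.

To a proper closed subset $Z$ of an $n$-dimensional variety $X$ one can attach
a residue $\Res_Z(X)$, which is an integral combination of birational classes
of varieties of dimension $n-1$. If $Z$ is complete and its inverse image in a
resolution is a simple normal crossings divisor $\bigcup E_i$, then
\begin{equation}\label{snc}
\Res_Z(X)=\sum_{I\neq\emptyset}(-1)^{|I|-1}\,[E_I\times\PP^{|I|-1}],
\qquad E_I=\bigcap_{i\in I}E_i .
\end{equation}
This is the boundary class of Kontsevich and Tschinkel \cite{KT}. In general
many different classes survive in the sum. Theorem \ref{main} says that if $Z$
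is a suitable component of the fixed locus, the sum collapses to one class
$[Y]$, and $X$ is birational to $Y\times\PP^1$. The theorem applies to tori,
unipotent groups, connected commutative linear groups, and Borel subgroups of
reductive groups. For nonsingular $X$ it includes the statement conjectured by
Carrell, but our subject is the singular case.

The proof uses weak factorization \cite{AKMW}, through an additive invariant
which vanishes on products with $\A^1$. This invariant is not ours. Its stable
form is due to Larsen and Lunts \cite{LL}. The form which keeps track of
dimension comes from Bittner's work \cite{Bittner}, and is implicit in the
graded Grothendieck rings of Nicaise and Ottem \cite{NO} and Burke
\cite{Burke}. We give its short construction in full.

The results fall short of a complete analogue of \cite{EG} in two ways. They
concern birational type, and do not compute Chow groups. Also, when there are
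several fixed components we need a hypothesis on the weights of the group,
and we do not know if it is necessary.

\section{Review of birational residues}

In this section we define the residue and show that it is local. Schemes are
reduced, separated and of finite type over $k$, and varieties are irreducible.
A resolution is a proper birational morphism from a smooth variety.

A {\em cylinder} is a scheme isomorphic to $S\times\A^1$ for some scheme $S$.
A scheme is a {\em union of cylinders} if it is a finite disjoint union of
locally closed subschemes which are cylinders. A function $\rho$ from
isomorphism classes of schemes to an abelian group is {\em additive} if
$\rho(S)=\rho(S')+\rho(S-S')$ for every closed $S'\subset S$.

We use the following form of weak factorization \cite[Theorem 0.1.1]{AKMW}.
A birational map between smooth complete varieties $V'$ and $V$ factors
through a chain of smooth complete varieties $V'=V_0,V_1,\dots,V_l=V$. Each
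step is a blow-up with smooth irreducible center, or the inverse of one.
Moreover, for each $i$ at least one of the induced maps from $V_i$ to $V'$
and to $V$ is a morphism.

\begin{lemma}\label{invariance}
Let $\rho$ be an additive function on schemes of dimension less than $d$
which vanishes on cylinders.

$(1)$ If $f:V'\to V$ is a proper birational morphism of smooth
$d$-dimensional varieties and $Z\subsetneq V$ is closed, then
$\rho(f^{-1}Z)=\rho(Z)$.

$(2)$ If $O$ is a smooth $d$-dimensional variety, then $\rho(\bar O-O)$ is the
same for all smooth completions $\bar O$ of $O$.
\end{lemma}

\begin{proof}
(1) By the theorems of Nagata and Hironaka, $f$ extends to a morphism of
smooth completions $\bar V'\to\bar V$. Because $f$ is proper, the inverse
image of $V$ is $V'$. Apply weak factorization to $\bar V'\to \bar V$. Every
$V_i$ maps to $\bar V$, and these morphisms commute with the blow-ups, since
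they do so on a dense open set. It is thus enough to show that
$\rho(b^{-1}S)=\rho(S)$, where $b$ is the blow-up of a smooth
$d$-dimensional variety along a smooth center $C$ of codimension $c$, and $S$
is locally closed of dimension less than $d$.

Over $S-C$ the map $b$ is an isomorphism. Stratify $S\cap C$ by subschemes
$S_j$ on which the normal bundle of $C$ is trivial. Then
$b^{-1}S_j\cong S_j\times\PP^{c-1}$ is the disjoint union of $S_j$ and the
cylinders $S_j\times\A^a$ for $0<a<c$. Hence $\rho(b^{-1}S_j)=\rho(S_j)$.

(2) Any two smooth completions are dominated by a third. Its boundary is the
inverse image of the boundary of each of the first two, so (1) applies.
\end{proof}

Let $B_m$ be the free abelian group on the birational classes of
$m$-dimensional varieties. If $Y$ has pure dimension $m$, then $[Y]\in B_m$
denotes the sum of the classes of its irreducible components.

\begin{prop}\label{rho}
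There is an additive function $\rho_m$ from schemes of dimension at most $m$
to $B_m$ such that

$(a)$ $\rho_m(V)=[V\times\PP^{m-\dim V}]$ if $V$ is a smooth complete variety;

$(b)$ $\rho_m$ vanishes on cylinders.
\end{prop}

\begin{proof}
We construct $\rho=\rho_m$ on schemes of dimension at most $d$ by induction on
$d\le m$, starting from $\rho(\emptyset)=0$. Suppose that $\rho$ is defined,
with all the stated properties, in dimensions less than $d$. For a smooth
$d$-dimensional variety $O$ with smooth completion $\bar O$, set
$$\rho(O)=[O\times\PP^{m-d}]-\rho(\bar O-O).$$
This is well defined by Lemma \ref{invariance}(2), and it satisfies (a). If
$O'\subset O$ is open and nonempty, we may use the same completion for both,
and we find
\begin{equation}\label{shrink}
\rho(O)=\rho(O')+\rho(O-O').
\end{equation}

If $S$ is any scheme of dimension $d$, choose disjoint smooth
$d$-dimensional open subvarieties $O_j$ whose union has complement of
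dimension less than $d$, and set
$$\rho(S)=\sum_j\rho(O_j)+\rho\Big(S-\bigcup_j O_j\Big).$$
By \eqref{shrink} this is unchanged when the $O_j$ are shrunk, so it is
independent of their choice. Given a closed subscheme $S'$, we can choose each
$O_j$ to lie in $S'$ or in $S-S'$. Additivity now follows from additivity in
lower dimensions.

To check (b), we may stratify and assume that the cylinder is $S\times\A^1$
with $S$ a smooth variety of dimension $d-1$. Let $\bar S$ be a smooth
completion. The boundary of $S\times\A^1$ in $\bar S\times\PP^1$ is the
disjoint union of $\bar S\times\{\infty\}$ and $(\bar S-S)\times\A^1$. The
second piece is a cylinder of dimension less than $d$. Therefore
$$\rho(S\times\A^1)=[S\times\A^1\times\PP^{m-d}]-[\bar S\times\PP^{m-d+1}]=0.
\qedhere$$
\end{proof}

\begin{defn}
Let $X$ be a variety of dimension $n\ge1$, let $Z\subsetneq X$ be closed, and
let $\pi:V\to X$ be a resolution. The residue of $X$ along $Z$ is
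$$\Res_Z(X)=\rho_{n-1}(\pi^{-1}Z)\in B_{n-1}.$$
\end{defn}

Any two resolutions are dominated by a third, so by Lemma \ref{invariance}(1)
the residue does not depend on $\pi$. Formula \eqref{snc} follows from
Proposition \ref{rho}(a) by inclusion and exclusion.

\begin{prop}\label{local}
Let $p\in X$ and $p'\in X'$ be closed points of normal varieties of positive
dimension. If $\hat\OO_{X,p}\cong\hat\OO_{X',p'}$ as $k$-algebras, then
$\Res_p(X)=\Res_{p'}(X')$.
\end{prop}

\begin{proof}
By Artin approximation \cite[Corollary 2.6]{Artin}, the pairs $(X,p)$ and
$(X',p')$ have a common \'etale neighborhood $(W,w)$. We may take $W$
connected. It is normal, and hence is a variety. If $V\to X$ is a resolution,
so is $V\times_XW\to W$, and the fiber over $w$ is isomorphic to the fiber
over $p$. Thus $\Res_p(X)=\Res_w(W)$. The same argument applies to $X'$.
\end{proof}

\section{Localization}

This section contains the main theorem. The idea is that, in a resolution of
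$X$, the part which does not lie over a certain fixed component is a union of
cylinders. We first compute $\rho_{n-1}$ for a closed set with such a
complement.

\begin{prop}\label{cyl}
Let $V$ be a smooth complete variety of dimension $n\ge1$, and let
$Z\subsetneq V$ be closed. Suppose that $V-Z$ is a union of cylinders, and let
$Y\times\A^1$ be the cylinder which is dense. Then $\rho_{n-1}(Z)=[Y]$.
\end{prop}

\begin{proof}
After refining the decomposition we may assume that $Y$ is smooth. The
cylinder $O=Y\times\A^1$ is dense and locally closed, so it is open in $V$.
All the other cylinders have dimension less than $n$. By Proposition
\ref{rho}(b),
$$\rho_{n-1}(Z)=\rho_{n-1}(V-O).$$
By Lemma \ref{invariance}(2) the right side can be computed in any smooth
completion of $O$. Take $\bar Y\times\PP^1$, where $\bar Y$ is a smooth
completion of $Y$. This gives
$$\rho_{n-1}(Z)=\rho_{n-1}(\bar Y\times\{\infty\})+
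\rho_{n-1}\big((\bar Y-Y)\times\A^1\big)=[Y].\qedhere$$
\end{proof}

If a group $H$ acts on a variety $X$, we write $X/H$ for any variety with
function field $k(X)^H$.

\begin{lemma}\label{unip}
If a unipotent group $U$ acts on a scheme $S$ without fixed points, then $S$
is a union of cylinders. If $S$ is a variety, the dense cylinder can be taken
of the form $(S/H)\times\A^1$, where $H\subset U$ is a closed subgroup whose
general orbits are curves.
\end{lemma}

\begin{proof}
First let $U=\G_a$. All stabilizers are trivial, because $k$ has
characteristic zero. By Rosenlicht's theorems on quotients and cross-sections
\cite[Theorems 2 and 10]{Rosenlicht}, a variety with such an action has a
nonempty invariant open subset which is equivariantly isomorphic to
$Y\times\G_a$, with trivial action on $Y$. The irreducible components of $S$
are invariant, so the result follows by Noetherian induction.

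In general, choose normal subgroups $1=U_0\subset U_1\subset\dots\subset U_r=U$
with $U_i/U_{i-1}\cong\G_a$. Then $S$ is the disjoint union of the sets
$S^{U_{i-1}}-S^{U_i}$, and $U_i/U_{i-1}$ acts on the $i$-th of these without
fixed points. For $H$ take the first $U_i$ which acts nontrivially.
\end{proof}

For the multiplicative group we use the theorem of Bia\l ynicki-Birula
\cite{BB}. Let $\lambda$ be an action of $\G_m$ on a smooth complete variety
$V$, and let $C$ be a component of the fixed locus $V^\lambda$. Let $V_C^+$
(resp.\ $V_C^-$) be the set of $v$ such that $\lambda(t)v$ tends to a point
of $C$ as $t\to0$ (resp.\ $t\to\infty$). These sets are locally closed.
Locally over $C$, the set $V_C^\pm$ is equivariantly a product with a
representation of dimension $d_C^\pm$, and
$\dim C+d_C^++d_C^-=\dim V$. Exactly one of the sets $V_C^+$ is dense, so
there is exactly one component $C_0$ with $d_{C_0}^-=0$.

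Now let $\lambda$ act on a normal complete variety $X$, and let $\pi:V\to X$
be an equivariant resolution. We call $S=\pi(C_0)$ the {\em source} of
$\lambda$. It is the closure of the set of limits, as $t\to0$, of general
points of $X$.

\begin{lemma}\label{source}
$(1)$ The source $S$ is a connected component of $X^\lambda$.

$(2)$ If $\lim_{t\to\infty}\lambda(t)x\in S$, then $x\in S$.

$(3)$ $V-\pi^{-1}S$ is a union of cylinders. If $\lambda$ acts nontrivially,
the dense cylinder can be taken of the form $(X/\G_m)\times\A^1$.
\end{lemma}

\begin{proof}
Let $s\in S$. By Sumihiro's theorem \cite{Sumihiro}, $s$ has an invariant
affine neighborhood $W=\Spec A$. Grade $A$ so that
$f(\lambda(t)x)=t^jf(x)$ for $f\in A_j$. Since $X-W$ is closed and invariant,
any point having one of its limits in $W$ lies in $W$. The points whose limit
as $t\to0$ is in $S\cap W$ therefore form a dense subset of $W$. A function of
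negative degree vanishes at all these points, so $A_j=0$ for $j<0$.

It follows that taking the limit as $t\to0$ is a surjective morphism
$W\to W^\lambda=\Spec A_0$. It sends a dense set into the closed set
$S\cap W$, so $W^\lambda=S\cap W$. Thus $S$ is open in $X^\lambda$. It is also
closed and irreducible, which proves (1). If
$\lim_{t\to\infty}\lambda(t)x=s$, then $x\in W$ and all functions of positive
degree vanish at $x$. Hence $x\in W^\lambda$, which proves (2).

By (1), for each component $C$ of $V^\lambda$ the image $\pi(C)$ is either
contained in $S$ or disjoint from it. By (2), $V-\pi^{-1}S$ is the union of
the sets $V_C^-$ for the components of the second kind. None of these
components is $C_0$, so each has $d_C^->0$, and $V_C^-$ is a union of
cylinders. If $\lambda$ acts nontrivially then $S\ne X$, and one of these sets
is dense. It contains an open subset $C'\times\A^d$, with a nontrivial linear
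action on $\A^d$. The quotient of this open set by $\G_m$ is birational to
$C'\times\A^{d-1}$. This proves (3).
\end{proof}

Let $G$ be a connected solvable linear group, with maximal torus $T$ and
unipotent radical $U$. We say that $G$ is {\em one-sided} if the nonzero
weights of $T$ on $\Lie U$ lie in an open half-space. This holds if $G$ is a
torus, is unipotent, is commutative, or is a Borel subgroup of a reductive
group.

\begin{thm}[localization]\label{main}
Let a one-sided group $G$ act nontrivially on a normal complete variety $X$.
Then there are a connected component $F$ of $X^G$ and a connected subgroup
$H\subset G$, whose general orbits are curves, such that
$$\Res_F(X)=[X/H].$$
Moreover, $X$ is birational to $(X/H)\times\PP^1$. If $G$ is unipotent, then
$F=X^G$. If $G=\G_m$, then $F$ may be taken to be the source.
\end{thm}

\begin{proof}
Let $\pi:V\to X$ be a $G$-equivariant resolution
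\cite[Proposition 3.9.1]{Kollar}. Choose a one-parameter subgroup $\lambda$ of
$T$ which is negative on every nonzero weight of $\Lie U$, and for which
$X^\lambda=X^T$. This is possible because the first condition defines a
nonempty open cone, while by Sumihiro's theorem the second holds outside
finitely many hyperplanes. Let $S$ be the source of $\lambda$. (If $T$ acts
trivially, then $S=X$.)

We claim that $S$ is $U$-invariant. Let $u\in U$ and $s\in S$. The exponential
map $\Lie U\to U$ is a $T$-equivariant isomorphism of varieties. Hence, as
$t\to\infty$, the element $\lambda(t)u\lambda(t)^{-1}$ tends to an element
$u_0$ of the centralizer of $T$ in $U$. This centralizer is connected and
preserves $X^\lambda$, so by Lemma \ref{source}(1) it preserves $S$. Now
$$\lim_{t\to\infty}\lambda(t)us=
\lim_{t\to\infty}\big(\lambda(t)u\lambda(t)^{-1}\big)s=u_0s\in S,$$
and Lemma \ref{source}(2) gives $us\in S$, as claimed.

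Set $F=S^U$. The torus acts trivially on $S$, so $F=S\cap X^G$, and $F$ is
open and closed in $X^G$. The fixed locus of a unipotent group on a connected
complete scheme is nonempty by Borel's theorem, and connected by a theorem of
Horrocks \cite{Horrocks}. Hence $F$ is a connected component of $X^G$. Since
the action is nontrivial, $F\neq X$.

We have a disjoint union
$$V-\pi^{-1}F=(V-\pi^{-1}S)\ \sqcup\ \pi^{-1}(S-F).$$
The first piece is a union of cylinders by Lemma \ref{source}(3). The group
$U$ acts on the second piece without fixed points, so this piece is a union of
cylinders by Lemma \ref{unip}. If $T$ acts nontrivially, the first piece is
dense, and we let $H$ be the image of $\lambda$. Otherwise the second piece is
dense, and we take $H$ from Lemma \ref{unip}. In both cases the dense cylinder
has the form $(X/H)\times\A^1$, and Proposition \ref{cyl} gives the formula.
The last two assertions are clear from the construction of $F$.
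\end{proof}

When there is only one closed orbit, no hypothesis on the group is needed.

\begin{cor}\label{oneorbit}
Let a connected linear algebraic group $G$ act on a normal complete variety
$X$ of positive dimension with only one closed orbit, and let $p$ be a point
of that orbit. Then $\Res_p(X)=[Y]$ for a variety $Y$ such that $X$ is
birational to $Y\times\PP^1$.

Consequently, if $(X',G',p')$ is another such triple and
$\hat\OO_{X,p}\cong\hat\OO_{X',p'}$, then $X$ and $X'$ are birational.
\end{cor}

\begin{proof}
The closed orbit is complete, so the stabilizer of $p$ contains a Borel
subgroup $B=TU$. The $G$-orbit of any $B$-fixed point is closed, and a closed
orbit $G/P$ contains just one $B$-fixed point. Thus $X^B=\{p\}$.

Let $W$ be a $T$-invariant affine neighborhood of $p$. The scheme $X^U-W$ is
complete and $T$-invariant, and has no $T$-fixed point. By Borel's theorem it
is empty. So $X^U$ is both complete and affine, and is therefore finite. The
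connected group $T$ must fix its points, whence $X^U=\{p\}$. Apply Theorem
\ref{main} to $U$. The last assertion follows from Proposition \ref{local}.
\end{proof}

\noindent{\bf Remark.} The groups $G$ and $G'$ need not be the same, and the
isomorphism of local rings need not respect the actions. The corollary also
restricts the singularities which can occur at $p$, since all but one of the
terms of \eqref{snc} must cancel. For example, if $X$ is a surface, the
exceptional curves over $p$ in a normal crossings resolution form a tree, and
at most one of them is irrational.

\medskip

\noindent{\bf Remark.} Normality was used only for the torus, so for unipotent
$G$ Theorem \ref{main} holds for every complete variety. For $\G_m$ it cannot
be dropped: the residue at the node of a nodal cubic is twice the class of a
point. If $G$ is solvable but not one-sided, one can still apply the theorem
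to $U$. We do not know whether $X^U$ can then be replaced by a component of
$X^G$.

\section{Explicit localization}

In this section we compute the local term for two classes of singularities.
For the first class the computation is an application of the localization
theorem itself, to a different variety and a different group.

By a {\em cone} we mean a variety $C=\Spec A$, where
$A=\bigoplus_{j\ge0}A_j$ is a finitely generated normal graded domain with
$A_0=k$ and $A\ne k$. The generators may have different degrees. A point
$p\in X$ is {\em conical of type $C$} if $\hat\OO_{X,p}$ is isomorphic to the
completed local ring of $C$ at its vertex.

\begin{prop}\label{cone}
If a point $p$ of a normal variety $X$ is conical of type $\Spec A$, then
$\Res_p(X)=[\Proj A]$.
\end{prop}

\begin{proof}
Let $z$ be a variable of degree one. The variety $\bar C=\Proj A[z]$ is normal
and projective, and contains $\Spec A$ as the open set $z\neq0$. The action of
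$\G_m$ given by the grading of $A$ extends to $\bar C$. Its source is the
vertex, and its field of invariants is the function field of $\Proj A$. By
Theorem \ref{main}, the residue of $\bar C$ at the vertex is $[\Proj A]$. Now
use Proposition \ref{local}.
\end{proof}

\begin{thm}[explicit localization]\label{explicit}
Let a connected linear algebraic group $G$ act on a normal complete variety
$X$ of positive dimension.

$(1)$ Suppose that there is only one closed orbit, and that its points are
conical of type $C=\Spec A$. Then $X$ is birational to $C$. If $G=\G_a$, then
in addition $X/\G_a$ is birational to $\Proj A$.

$(2)$ Suppose that $G$ is one-sided with finitely many fixed points
$p_1,\dots,p_r$, and that $p_i$ is conical of type $C_i$. Then $X$ is
birational to one of the $C_i$.
\end{thm}

\begin{proof}
The cone $\Spec A$ is birational to $\Proj A\times\PP^1$. Combine Proposition
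\ref{cone} with Corollary \ref{oneorbit} for the first assertion of (1), and
with Theorem \ref{main} for (2). If $G=\G_a$ in (1), the closed orbit is the
only fixed point, and the subgroup $H$ of Theorem \ref{main} must be $G$.
\end{proof}

\subsection{Vector fields}
Part (2) can be restated in the setting of Bott's formula. A zero of a vector
field $\xi$ on $X$ is a point whose maximal ideal is preserved by $\xi$.

\begin{cor}
Let $X$ be a normal complete variety of positive dimension, with a vector
field whose zero set is finite and nonempty. Then at one of the zeros the
residue is the class of a variety $Y$, and $X$ is birational to
$Y\times\PP^1$. If all the zeros are conical, then $X$ is birational to one of
the corresponding cones.
\end{cor}

\begin{proof}
The vector fields on $X$ form the Lie algebra of the algebraic group
$\operatorname{Aut}^0(X)$. Let $G$ be the smallest closed subgroup whose Lie
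algebra contains the given field. Then $G$ is connected and commutative, and
its fixed points are the zeros. If $p$ is one of them, $G$ acts faithfully on
$\OO_{X,p}/\mathfrak m_p^j$ for large $j$. Hence $G$ is linear, and it is
one-sided. Apply Theorems \ref{main} and \ref{explicit}.
\end{proof}

\subsection{Nondegenerate hypersurface singularities}
We turn to a class of singularities which need not be conical. Let $f$ be a
polynomial in $x_0,\dots,x_n$ which vanishes to order at least two at the
origin. For a compact face $\gamma$ of its Newton polyhedron at the origin,
let $f_\gamma$ be the sum of the terms of $f$ which lie on $\gamma$. Let
$H_\gamma\subset\G_m^{n+1}$ be the zero scheme of $f_\gamma$. Recall that $f$
is {\em nondegenerate} if every $H_\gamma$ is smooth.

\begin{prop}
In the situation of Corollary \ref{oneorbit}, suppose that
$\hat\OO_{X,p}\cong k[[x_0,\dots,x_n]]/(f)$ with $f$ nondegenerate. Then $X$ is
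birational to an irreducible component of some $H_\gamma$.
\end{prop}

\begin{proof}
A small neighborhood $X'$ of the origin in $\{f=0\}$ is a normal variety, and
by Proposition \ref{local} we may compute the residue there. We use the
standard toric resolution \cite{Varchenko}. Take a smooth subdivision of the
positive orthant which refines the dual fan of the Newton polyhedron, and let
$V$ be the strict transform of $X'$. If $X'$ is small enough, then $V$ is
smooth, and along the fiber over the origin it is transverse to the torus
orbits $O_\sigma$.

This fiber is the union of the smooth complete schemes
$D_\sigma=V\cap\bar O_\sigma$, where $\sigma$ runs over the cones which meet
the interior of the orthant. A nonempty intersection of such schemes is again
one of them. By inclusion and exclusion, $\Res_0(X')$ is an integral
combination of the classes $[D\times\PP^{\dim\sigma-1}]$, with $D$ a component
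of some $D_\sigma$. By Corollary \ref{oneorbit} it equals a single class
$[Y]$, so $[Y]$ is one of these classes. Therefore $X$ is birational to
$D\times\G_m^{\dim\sigma}$ for some such $D$.

By transversality, $V\cap O_\sigma$ is dense in $D_\sigma$. Finally,
$(V\cap O_\sigma)\times\G_m^{\dim\sigma}\cong H_\gamma$, where $\gamma$ is the
compact face on which the vectors in the relative interior of $\sigma$ are
minimal.
\end{proof}

\section{Examples}\label{examples}

We first apply Theorem \ref{explicit} to some familiar singularities. We then
show that every birational class occurs as a residue, and work out one residue
by hand.

\subsection{Toric, Schubert and quotient singularities}
Every point of a normal toric variety is conical, with a toric cone as its
type. Every point of a Schubert variety in $G/P$ is a translate of a torus
fixed point. Such a fixed point has an affine neighborhood in the Schubert
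variety which is contracted to it by a one-parameter subgroup, and this
neighborhood is a rational cone. A quotient singularity is conical of type
$\A^n/\Gamma$, for a finite subgroup $\Gamma\subset GL_n$. This gives the
following result.

\begin{cor}
Let $X$ and $p$ be as in Corollary \ref{oneorbit}.

$(1)$ If $\hat\OO_{X,p}$ is isomorphic to the completed local ring of a point
on a normal toric variety or on a Schubert variety, then $X$ is rational.

$(2)$ If $p$ is a quotient singularity of type $\A^n/\Gamma$, then $X$ is
birational to $\A^n/\Gamma$. \qed
\end{cor}

In (2) the variety need not be rational. Let $\G_a$ act on $(\PP^1)^n$ by
simultaneous translation of the coordinates. The only fixed point is
$(\infty,\dots,\infty)$. The action commutes with any group $\Gamma$ of
permutations of the factors, so it descends to $(\PP^1)^n/\Gamma$, again with
one fixed point. By Saltman's theorem \cite{Saltman}, there are permutation
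groups for which this quotient is not rational.

\subsection{Arbitrary residues}
Let $Y$ be any affine variety, closed in $\A^{N-1}$. Define
$q:\A^N\to\A^{N-1}$ by $q(x)=(x_1-x_N,\dots,x_{N-1}-x_N)$. Then
$q^{-1}Y\cong Y\times\A^1$ is invariant under simultaneous translation. Let
$X$ be the normalization of its closure in $(\PP^1)^N$. The group $\G_a$ acts
on $X$. The fixed locus lies over $(\infty,\dots,\infty)$, so it is finite.
It is also connected, so it is one point $p$. By Theorem \ref{main},
$\Res_p(X)=[Y]$.

Thus the existence of an action with one fixed point places no restriction on
the birational type of a singular variety, other than that it be ruled. All of
the remaining birational information is carried by the singularity.

\subsection{A singular double cover}
Let $c_1,\dots,c_{2m}$ be distinct elements of $k$, with $m\ge2$, and put
$f(s)=\prod(s-c_i)$. Let $X$ be the double cover of $\PP^1\times\PP^1$ given by
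$$y^2=f(x_1-x_2).$$
Its branch curve is the reduced union of the $(1,1)$-curves
$\Delta_i=\{x_1-x_2=c_i\}$, so $X$ is normal. Simultaneous translation of
$x_1$ and $x_2$ lifts to $X$. There is one fixed point $p$, lying over
$(\infty,\infty)$. The quotient $X/\G_a$ is the hyperelliptic curve $Y$ with
equation $y^2=f(s)$. We will recover $Y$ from a resolution of $p$.

In the local coordinates $z_j=1/x_j$, the curve $\Delta_i$ has equation
$$z_2=z_1+c_iz_1^2+\cdots.$$
Any two of these curves are tangent at the origin, and since
$\Delta_i\cdot\Delta_j=2$ they meet nowhere else. Blow up the origin, with
exceptional curve $E_1$. Then blow up the point of $E_1$ through which all the
strict transforms pass, with exceptional curve $E_2$. The strict transforms of
the $\Delta_i$ are now disjoint, and they miss $E_1$. In a suitable coordinate
$s$ on $E_2$, they meet $E_2$ at the points $s=c_i$, while $E_1$ meets $E_2$ at
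$s=\infty$.

The curves $E_1$ and $E_2$ occur in the total transform of the branch curve
with the even multiplicities $2m$ and $4m$. The normalized double cover is
therefore branched only along the strict transforms, and is a resolution of
$X$. Over $E_2$ lies the curve $Y$. Over $E_1$ lie two disjoint copies of
$\PP^1$, each meeting $Y$ transversally in one point. Formula \eqref{snc} gives
$$\Res_p(X)=[Y]+2[\PP^1]-2[\mathrm{pt}\times\PP^1]=[Y],$$
as the localization theorem predicts.

The same example shows that for $\G_a$ the fixed locus does not control the
Chow groups of a singular variety as it does in \cite{EG}. The surface $X$
contains an open set $Y^0\times\A^1$, with $Y^0$ open in $Y$. Hence $A_1(X)$
maps onto $\operatorname{Pic}(Y^0)$, which is not finitely generated, although
the fixed locus is a point.

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W\l odarczyk,
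{\em Torification and factorization of birational maps},
J. Amer. Math. Soc. {\bf 15} (2002), 531--572.

\bibitem[Ar]{Artin} M. Artin,
{\em Algebraic approximation of structures over complete local rings},
Publ. Math. IH\'ES {\bf 36} (1969), 23--58.

\bibitem[BB]{BB} A. Bia\l ynicki-Birula,
{\em Some theorems on actions of algebraic groups},
Ann. of Math. {\bf 98} (1973), 480--497.

\bibitem[Bi]{Bittner} F. Bittner,
{\em The universal Euler characteristic for varieties of characteristic zero},
Compos. Math. {\bf 140} (2004), 1011--1032.

\bibitem[Bo]{Bott} R. Bott,
{\em Vector fields and characteristic numbers},
Michigan Math. J. {\bf 14} (1967), 231--244.

\bibitem[Br]{Brion} M. Brion,
{\em Equivariant Chow groups for torus actions},
Transform. Groups {\bf 2} (1997), 225--267.

\bibitem[Bu]{Burke} A. Burke,
{\em Involution on the graded Grothendieck ring of varieties and
$\mathbb D$-singularities}, preprint, 2025.

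\bibitem[Ca]{Carrell} J. B. Carrell,
{\em Torus actions and cohomology},
Encyclopaedia Math. Sci. {\bf 131}, Springer, 2002, 83--158.

\bibitem[CL]{CL} J. B. Carrell and D. Lieberman,
{\em Holomorphic vector fields and Kaehler manifolds},
Invent. Math. {\bf 21} (1973), 303--309.

\bibitem[EG]{EG} D. Edidin and W. Graham,
{\em Localization in equivariant intersection theory and the Bott residue
formula}, Amer. J. Math. {\bf 120} (1998), 619--636.

\bibitem[GGL]{GGL} T. Gui, P. L. Guo and Z. Lin,
{\em Equivariant multiplicities and torsion at attractive fixed points},
arXiv:2609.35600.

\bibitem[Ho]{Horrocks} G. Horrocks,
{\em Fixed point schemes of additive group actions},
Topology {\bf 8} (1969), 233--242.

\bibitem[Ko]{Kollar} J. Koll\'ar,
{\em Lectures on resolution of singularities},
Ann. of Math. Studies {\bf 166}, Princeton Univ. Press, 2007.

\bibitem[KT]{KT} M. Kontsevich and Yu. Tschinkel,
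{\em Specialization of birational types},
Invent. Math. {\bf 217} (2019), 415--432.

\bibitem[LL]{LL} M. Larsen and V. Lunts,
{\em Motivic measures and stable birational geometry},
Mosc. Math. J. {\bf 3} (2003), 85--95.

\bibitem[NO]{NO} J. Nicaise and J. C. Ottem,
{\em A refinement of the motivic volume, and specialization of birational
types}, in Rationality of varieties, Progr. Math. {\bf 342}, Birkh\"auser, 2021.

\bibitem[Ro]{Rosenlicht} M. Rosenlicht,
{\em Some basic theorems on algebraic groups},
Amer. J. Math. {\bf 78} (1956), 401--443.

\bibitem[Sa]{Saltman} D. Saltman,
{\em Noether's problem over an algebraically closed field},
Invent. Math. {\bf 77} (1984), 71--84.

\bibitem[Su]{Sumihiro} H. Sumihiro,
{\em Equivariant completion},
J. Math. Kyoto Univ. {\bf 14} (1974), 1--28.

\bibitem[Va]{Varchenko} A. N. Varchenko,
{\em Zeta-function of monodromy and Newton's diagram},
Invent. Math. {\bf 37} (1976), 253--262.

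\end{thebibliography}
\end{document}
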